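\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{openproblem}[theorem]{Open Problem}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Finite Gelfand pairs of small doubling and semidirect products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,K)$ be a finite Gelfand pair and suppose that $G/K$ carries a connected invariant graph in which a ball of radius two is at most $M$ times as large as a ball of radius one. We prove that, modulo a normal subgroup whose orbits have bounded diameter, the pair has the form $(L\ltimes A,L)$, with $A$ abelian of bounded rank and $L$ of bounded order. All bounds depend only on $M$. In particular, this determines the structure of all finite Gelfand pairs of bounded valency. We deduce a Freiman theorem for Gelfand pairs. We also show that in bounded valency all subdegrees are bounded, the spectral gap obeys the sharp bound known for abelian Cayley graphs, and the random walk has no cutoff.
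\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Finite Gelfand pairs are the homogeneous spaces on which Fourier analysis is commutative. They supply the main examples of commutative association schemes \cite{BI}, a group theoretical home for many discrete orthogonal polynomials, and the standard models of exactly solvable random walks \cite{book,Diaconis}. By definition, a finite group $G$ and a subgroup $K$ form such a pair if no irreducible representation occurs twice in the space of functions on $X\coloneqq G/K$.

The known examples are of two kinds. Some come from symmetric groups and groups of Lie type, like the Johnson scheme and its $q$-analog. Others come from an abelian normal subgroup. The simplest of these are the pairs $(L\ltimes A,L)$ with $A$ abelian, whose spherical functions are averages of characters. Ceccherini-Silberstein, Scarabotti, and Tolli \cite{CST} characterized the Gelfand pairs of the more general form $(H\ltimes A,K\ltimes C)$, computed their spherical functions, and asked what happens for arbitrary extensions. Here we go in the opposite direction: we start from an arbitrary finite Gelfand pair and ask when it is forced to come from a semidirect product.

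The answer is that one numerical condition suffices. Let $S=KSK=S^{-1}$ be a generating set of $G$ containing $K$; this is the same thing as a connected invariant graph on $X$. Our main result (Theorem \ref{t:main}) says that if $|S^2|\leq M|S|$, then $G$ has a normal subgroup $F\subseteq S^c$ such that
\[
(G/F,\;KF/F)\cong(L\ltimes A,\;L),
\]
where $A$ is an abelian group with at most $c$ generators, $|L|\leq c$, and $c$ depends only on $M$. The hypothesis holds automatically, with $M=k+1$, if the graph has valency $k$. Thus every finite Gelfand pair of bounded valency is, up to fibers of bounded size, a Cayley graph of an abelian group.

The closest earlier results concern distance-transitive graphs, that is, Gelfand pairs whose $K$-orbits are the spheres of the graph. Cameron \cite{Cameron} proved, using the solution of the Sims conjecture \cite{CPSS}, that there are finitely many of them for each valency $k\geq3$; Weiss \cite{Weiss} gave another proof. Bang, Dubickas, Koolen, and Moulton \cite{BDKM} extended this to distance-regular graphs, as conjectured by Bannai and Ito. Park, Koolen, and Markowsky \cite{PKM} replaced the bound on the valency by a bound on the ratio between the sizes of the first two spheres, for graphs of large diameter. Symmetric association schemes with a connected relation of valency three were studied by Yamazaki \cite{Yamazaki}. For general Gelfand pairs there can be no finiteness theorem, because of the abelian examples. Our result shows that, up to bounded fibers, these are the only obstruction.

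For locally compact groups, Monod proved that Gelfand pairs have an Iwasawa decomposition \cite{Monod1}, and that a discrete group belonging to a Gelfand pair is a directed union of virtually abelian groups \cite[Appendix A]{Monod2}. Proposition \ref{p:small} below, which treats the case where $|K|$ is bounded, is a uniform version of the latter fact. The difficulty in the finite setting is that $|K|$ is not bounded in terms of the valency. Moreover, local considerations alone cannot prove the theorem, since it is false for regular trees. In additive combinatorics, the theorem of Breuillard, Green, and Tao \cite{BGT} describes approximate groups up to boundedly many cosets, and so it says nothing about a generating set of bounded size. The structure theorem of Tessera and Tointon \cite{TT} for vertex-transitive graphs assumes slow growth at a large scale. We assume nothing beyond scale two, and polynomial growth is part of the conclusion.

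Section \ref{s:prel} fixes the notation and states the results that we quote. In Section \ref{s:small} we treat pairs with a small stabilizer and then, following Cameron's use of the Sims conjecture, quotient maps with primitive fibers. In Section \ref{s:cover} we study the quotient maps that are coverings of graphs. The key observation is that commutativity forces the monodromy to act on a fiber by permutations of bounded displacement. Since the valency can drop at most $k$ times along a chain of quotients, these two cases yield the theorem for bounded valency, proved in Section \ref{s:valency}. In Section \ref{s:doubling} we reduce small doubling to bounded valency and derive a Freiman theorem. Section \ref{s:appl} contains the applications to spherical representations, eigenvalues, and random walks. We close with some open problems.

The classification of the finite simple groups enters only through the Sims conjecture. Our proofs use compactness and give no explicit value for the constants.

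\section{Preliminaries and notation}\label{s:prel}

Groups are not assumed to be finite unless this is stated. Given a group $G$ and a subgroup $K$, we set $X\coloneqq G/K$ and $x_0\coloneqq K$, and we denote by $G_x$ the stabilizer of $x\in X$. We write $(x,y)\approx(x',y')$ if the two pairs lie in the same $G$-orbit. The \emph{subdegrees} are the cardinalities of the $K$-orbits on $X$.

\begin{definition}
The pair $(G,K)$ is \emph{permutable} if $KgK\cdot KhK=KhK\cdot KgK$ for all $g,h\in G$, that is, if any two bi-$K$-invariant subsets of $G$ commute.
\end{definition}

A finite Gelfand pair is permutable, because its bi-$K$-invariant functions commute under convolution \cite[Chapter 4]{book}. This is the only property that our structure theorems use. If $(G,K)$ is permutable, then so are $(G,H)$ and $(H,K)$ for $K\leq H\leq G$, and so is $(G/N,KN/N)$ for $N\trianglelefteq G$.

\begin{lemma}\label{l:par}
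Let $(G,K)$ be permutable. For all $x,y,z\in X$ there exists $w\in X$ such that $(x,w)\approx(y,z)$ and $(w,z)\approx(x,y)$.
\end{lemma}
\begin{proof}
We may suppose that $x=x_0$, $y=gx_0$, and $z=ghx_0$. Write $gh=h'g'$ with $h'\in KhK$ and $g'\in KgK$, and take $w\coloneqq h'x_0$.
\end{proof}

We call $S\subseteq G$ \emph{admissible} if $K\subseteq S=KSK=S^{-1}$, the set $S/K$ is finite, and $S$ generates $G$. Joining distinct cosets $gK$ and $hK$ whenever $g^{-1}h\in S$, we obtain a connected, locally finite, $G$-invariant graph on $X$, and every such graph arises in this way. We denote its distance by $d$. The ball of radius $r$ about $x_0$ is $S^r/K$, and we denote its cardinality by $\beta(r)$. The \emph{valency} is $\beta(1)-1$.

If $K\leq H\leq G$, we endow $Y\coloneqq G/H$ with the quotient graph, defined by $HSH$. The projection $p\colon X\to Y$ is a \emph{covering} if it maps the neighbors of every $x\in X$ bijectively onto the neighbors of $p(x)$.

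\begin{lemma}\label{l:quot}
With the above notation, suppose that $(G,K)$ is permutable.
\begin{enumerate}[{\rm (1)}]
\item Every neighbor of $p(x)$ is the image of a neighbor of $x$. In particular, the valency of $Y$ does not exceed that of $X$.
\item If the two valencies are equal, then $p$ is a covering. Otherwise, every fiber of $p$ contains two distinct points at distance at most $2$.
\item If $H\subseteq S^c$, then $d(p(x),p(x'))\leq d(x,x')\leq d(p(x),p(x'))+c$ for all $x,x'\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $H$ and $S$ commute, $HSH=SH$. This gives (1) and the first part of (2). If the valency drops, then a neighbor of $x$ lies in the fiber of $x$, or two neighbors of $x$ lie in a common fiber; and $G$ permutes the fibers transitively. Finally, paths in $Y$ lift to $X$ by (1), and this gives (3).
\end{proof}

\begin{definition}
A normal subgroup $F$ of $G$ is \emph{affine} for $(G,K)$ if $G/F$ acts faithfully on $G/KF$ and has an abelian normal subgroup $A$ acting regularly.
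\end{definition}

\begin{remark}\label{r:affine}
In this case $G/F=L\ltimes A$ with $L\coloneqq KF/F$, and the set of $F$-orbits on $X$ is identified with $A$. If $(G,K)$ is permutable and the graph on $X$ has valency $k$, then the quotient graph is the Cayley graph of $A$ with respect to a symmetric $L$-invariant generating set $\Sigma$, and $|\Sigma|\leq k$ by Lemma \ref{l:quot}. The group $L$ acts faithfully on $\Sigma$, so that $|L|\leq k!$.
\end{remark}

We shall use the following four theorems.

\begin{theorem}[The Sims conjecture \cite{CPSS}]\label{t:sims}
If a finite primitive permutation group preserves a connected graph of valency at most $k$, then the order of a point stabilizer is bounded in terms of $k$.
\end{theorem}

\begin{theorem}[Schlichting \cite{Schlichting}, Bergman--Lenstra \cite{BL}]\label{t:schl}
If the subdegrees of $(G,K)$ are bounded by a finite constant, then there is $N\trianglelefteq G$ such that $K\cap N$ has finite index in both $K$ and $N$.
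\end{theorem}

An automorphism $\gamma$ of a graph is said to have \emph{finite displacement} if $\sup_x d(x,\gamma x)<\infty$. These automorphisms form a normal subgroup of the automorphism group.

\begin{theorem}[Trofimov \cite{Trofimov}; see also \cite{GISWW}]\label{t:trof}
Let $\Phi$ be a connected locally finite graph whose automorphisms of finite displacement act transitively. Then $\Aut(\Phi)$ preserves a partition of $\Phi$ into finite classes such that these automorphisms induce an abelian group on the set of classes.
\end{theorem}

A finite symmetric subset $T$ of a group is an \emph{$m$-approximate group} if $1\in T$ and $T^2\subseteq ET$ for a symmetric set $E$ with $|E|\leq m$.

\begin{theorem}[Breuillard--Green--Tao {\cite[Theorem 1.6 and Corollary 2.11]{BGT}}]\label{t:bgt}
For every $m$ there is $c$ with the following property. If $T$ is an $m$-approximate group, then $T^4$ contains a subgroup $H_1$ and elements $u_1,\dots,u_c$ normalizing $H_1$ such that, setting $G_1\coloneqq\langle H_1,u_1,\dots,u_c\rangle$, the group $G_1/H_1$ is nilpotent of class at most $c$, and $T$ is covered by $c$ left cosets of $G_1$.
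\end{theorem}

\section{Small stabilizers and primitive fibers}\label{s:small}

\begin{proposition}\label{p:small}
For every $m$ there is $c$ with the following property. If $(G,K)$ is permutable and $S$ is an admissible set with $|S|\leq m$, then $G$ has an affine normal subgroup $F\subseteq S^c$.
\end{proposition}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $m$. Let $s\in S$ and $g\in G$. Lemma \ref{l:par}, applied to $g^{-1}x_0$, $x_0$, and $sx_0$, gives $w\in X$ and $t\in G$ such that
\[
(g^{-1}x_0,w)\approx(x_0,sx_0),\qquad tg^{-1}x_0=w,\qquad tx_0=sx_0.
\]
Thus $t\in sK$ and $gtg^{-1}\in KsK\subseteq S$. For given $t\in sK$ and $u\in S$, the set of all $g$ with $gtg^{-1}=u$ is empty or a coset of the centralizer of $t$. Hence $G$ is covered by at most $m^2$ cosets of centralizers of elements of $sK$. By Neumann's lemma \cite{Neumann}, one of these centralizers has index at most $m^2$. In other words, $sK$ contains an element $t_s$ with at most $m^2$ conjugates.

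Let $T$ be the union of the conjugacy classes of the elements $t_s$, $s\in S$, so that $|T|\leq m^3$. A subgroup of index at most $m^2$ has coset representatives in $S^{m^2}$, and therefore $T\subseteq S^{2m^2+1}$. The subgroup $D\coloneqq\langle T\rangle$ is normal, and $DK=G$ because $DK$ contains $S$. The center $Z(D)$ is the kernel of the conjugation action of $D$ on $T$, so its index is bounded. By Schur's theorem, the commutator subgroup $D'$ has bounded order. It is generated by the commutators of coset representatives of $Z(D)$, and these may be taken to be words of bounded length in $T$. It follows that $D'K\subseteq S^c$ with $c$ bounded.

Let $F$ be the kernel of the action of $G$ on $G/D'K$. Then $D'\leq F\subseteq S^c$ and $KF=D'K$. The normal subgroup $DF/F$ of $G/F$ is abelian and transitive on $G/KF$, hence regular.
\end{proof}

Let now $K\leq H\leq G$ and let $p\colon X\to Y$ be the projection. For $x,z\in X$ we have
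\begin{equation}\label{e:subdeg}
|G_xz|\leq|G_{p(x)}\,p(z)|\cdot|(G_x\cap G_{p(z)})z|.
\end{equation}
The first factor is a subdegree of $(G,H)$. We denote by $\delta(p)$ the supremum of the second factor over all $x,z\in X$. We shall estimate $\delta(p)$ in two situations. Here is the first.

\begin{proposition}\label{p:prim}
For every $k$ there is $b(k)$ with the following property. Let $(G,K)$ be a finite permutable pair with an admissible set of valency at most $k$. Suppose that $K$ is a maximal subgroup of $H$ and that $p\colon G/K\to G/H$ is not a covering. Then $\delta(p)\leq b(k)$.
\end{proposition}
\begin{proof}
We may suppose that $G$ is faithful on $X$. Then every prime divisor of $|G_x|$ is at most $k$. Indeed, an element of larger prime order that fixes a vertex also fixes all its neighbors, and $X$ is connected.

Let $\Phi$ be the fiber containing $z$ and let $P$ be the permutation group induced on $\Phi$ by $G_{p(z)}$. It is primitive, and it forms a permutable pair with its point stabilizer. Join two distinct points of $\Phi$ if their distance in $X$ is at most $2$. This graph is $P$-invariant and has valency at most $k^2$. It has an edge by Lemma \ref{l:quot}.(2), so it is connected by primitivity. By Theorem \ref{t:sims}, the point stabilizers of $P$ have order bounded in terms of $k$. By Proposition \ref{p:small}, $P$ then has an affine normal subgroup $F$ whose order is bounded in terms of $k$.

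If $F\neq1$, then $F$ is transitive and $|\Phi|\leq|F|$. If $F=1$, then $P=L\ltimes A$. By primitivity, $A$ is an elementary abelian $\ell$-group for some prime $\ell$, and its rank is at most $k^2$ by Remark \ref{r:affine}. If $\ell\leq k$, then $|\Phi|\leq k^{k^2}$. If $\ell>k$, then the image of $G_x\cap G_{p(z)}$ in $P$ meets $A$ trivially, so its order is at most $|L|\leq(k^2)!$. In all cases the orbit of $z$ is bounded in terms of $k$.
\end{proof}

\section{Coverings and their monodromy}\label{s:cover}

The second situation is that of a covering. Here there is no assumption on the fibers, and the groups may be infinite.

\begin{lemma}\label{l:trof}
Let $\Phi$ be as in Theorem \ref{t:trof}. There is $b$ such that, if a subgroup of $\Aut(\Phi)$ has finite orbits, then all its orbits have at most $b$ elements.
\end{lemma}
\begin{proof}
Let $P$ be the group induced by $\Aut(\Phi)$ on the classes in Theorem \ref{t:trof}. It has a transitive, hence regular, abelian normal subgroup $A$. The quotient graph is a connected locally finite Cayley graph of $A$. Therefore $A$ is finitely generated and, as in Remark \ref{r:affine}, it has finite index in $P$. A subgroup of $P$ with finite orbits meets $A$ inside the torsion subgroup $A_{\rm tor}$, so its order is at most $|A_{\rm tor}|\cdot[P:A]$. It remains to note that all classes have the same finite size.
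\end{proof}

\begin{proposition}\label{p:cover}
Let $(G,K)$ be a permutable pair with an admissible set, and let $K\leq H\leq G$. Suppose that $p\colon X\to Y$ is a covering and that $Y$ is quasi-isometric to a finitely generated abelian group. Then $\delta(p)<\infty$.
\end{proposition}
\begin{proof}
Each path $\alpha$ in $Y$ defines, by lifting, a bijection $\tau_\alpha$ from the fiber over its first vertex to the fiber over its last vertex. We claim that
\begin{equation}\label{e:transport}
(\tau_\alpha x,\tau_\alpha x')\approx(x,x')
\end{equation}
for all $x,x'$ in the first fiber. It suffices to check this when $\alpha$ is an edge. Lemma \ref{l:par}, applied to $x$, $x'$, and $\tau_\alpha x'$, gives $w$ with $(x,w)\approx(x',\tau_\alpha x')$ and $(w,\tau_\alpha x')\approx(x,x')$. By the first relation, $w$ is a neighbor of $x$. By the second, it lies in the fiber of $\tau_\alpha x'$. Since $p$ is a covering, $w=\tau_\alpha x$, and \eqref{e:transport} follows. In particular, $\tau_\alpha$ preserves the distance of $X$.

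Fix $y\in Y$ and set $\Phi\coloneqq p^{-1}(y)$. Finitely generated abelian groups are finitely presented, and large scale simple connectedness is a quasi-isometry invariant \cite[Chapter 6]{CH}. Hence there is $\rho$ such that the fundamental group of the graph $Y$ at $y$ is generated by loops $\gamma$ of the following form: run along a path $\alpha$, then along a closed path $\sigma$ of length at most $\rho$, and return along $\alpha$. For such a loop and for $x\in\Phi$, \eqref{e:transport} gives
\begin{equation}\label{e:displ}
d(x,\tau_\gamma x)=d(\tau_\alpha x,\tau_\sigma\tau_\alpha x)\leq\rho,
\end{equation}
however long $\alpha$ may be.

Make $\Phi$ into a locally finite graph by joining distinct points whose distance in $X$ is at most $\rho$. By \eqref{e:transport} and \eqref{e:displ}, each $\tau_\gamma$ is an automorphism of this graph that moves every vertex by at most one step. These automorphisms generate a transitive group, because $X$ is connected. So $\Phi$ is connected and Lemma \ref{l:trof} applies to it.

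For $x\in X$, the group $G_x\cap G_y$ acts on $\Phi$ by automorphisms, and its orbits are finite because $X$ is locally finite. Thus they have at most $b$ elements, with $b$ independent of $x$. As $G$ is transitive on $Y$, we get $\delta(p)\leq b$.
\end{proof}

\section{Gelfand pairs of bounded valency}\label{s:valency}

\begin{lemma}\label{l:qi}
Let $(G,K)$ be a permutable pair with an admissible set, whose subdegrees are bounded by a finite constant. Then $X$ is quasi-isometric to a finitely generated abelian group.
\end{lemma}
\begin{proof}
Let $N$ be as in Theorem \ref{t:schl}. The image of the admissible set in $G/N$ is finite, so Proposition \ref{p:small} applies to $(G/N,KN/N)$. Taking the preimage in $G$, we obtain an affine normal subgroup $F$ with $KF/K$ finite. Now use Remark \ref{r:affine} and Lemma \ref{l:quot}.(3).
\end{proof}

\begin{theorem}\label{t:valency}
For every $k$ there is $c=c(k)$ with the following property. Let $(G,K)$ be a finite Gelfand pair, or more generally a finite permutable pair, and let $S$ be an admissible set of valency at most $k$. Then $G$ has an affine normal subgroup $F\subseteq S^c$.

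Thus the $F$-orbits have diameter at most $c$, and $(G/F,KF/F)\cong(L\ltimes A,L)$, where $A$ is an abelian group with at most $k$ generators and $L$ embeds in $\Sym(k)$.
\end{theorem}
\begin{proof}
Suppose not. Then for each $n$ there is a triple $(G_n,K_n,S_n)$ as in the statement such that $S_n^n$ contains no affine normal subgroup.

\emph{Step 1: a chain of bounded length.}
Choose an unrefinable chain of subgroups from $K_n$ to $G_n$. By Lemma \ref{l:quot}, the valency of the quotient graphs does not increase along the chain, and a step that preserves it is a covering. So at most $k$ steps are not coverings. We compose consecutive coverings and insert identity maps if necessary. This gives subgroups
\[
K_n=H_{0,n}\leq H_{1,n}\leq\dots\leq H_{2k+1,n}=G_n
\]
such that each projection $p_{j,n}\colon G_n/H_{j,n}\to G_n/H_{j+1,n}$ is a covering or, by Proposition \ref{p:prim}, satisfies $\delta(p_{j,n})\leq b(k)$.

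\emph{Step 2: the limit has bounded subdegrees.}
Fix a nonprincipal ultrafilter, to which ``almost all $n$'' will refer, and denote by $G^*$, $K^*$, $H_j^*$, and $S^*$ the corresponding ultraproducts. The graph $G^*/H_j^*$ has valency at most $k$. The connected component of its base point is $Y_j\coloneqq\Gamma_j/H_j^*$, where $\Gamma_j$ is the subgroup generated by $S^*$ and $H_j^*$. The stabilizer in $G^*$ of any vertex of $Y_j$ is contained in $\Gamma_j$. By \L o\'s's theorem, $(\Gamma_j,H_j^*)$ is permutable and Lemma \ref{l:quot}.(1) holds for the projection $p_j\colon Y_j\to Y_{j+1}$. In particular, $p_j$ is surjective, and it identifies $Y_{j+1}$ with a quotient graph of the $\Gamma_j$-space $Y_j$.

We show, by downward induction on $j$, that the subdegrees of $(\Gamma_j,H_j^*)$ are bounded by a finite constant. This is clear for $j=2k+1$, since $Y_{2k+1}$ is a point. Assume it for $j+1$. By \eqref{e:subdeg}, it suffices to prove that $\delta(p_j)<\infty$. If $\delta(p_{j,n})\leq b(k)$ for almost all $n$, then $\delta(p_j)\leq b(k)$. Otherwise, $p_{j,n}$ is a covering for almost all $n$, and so is $p_j$. By Lemma \ref{l:qi}, $Y_{j+1}$ is quasi-isometric to a finitely generated abelian group, and Proposition \ref{p:cover} gives $\delta(p_j)<\infty$.

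\emph{Step 3: back to the finite groups.}
By Step 2 and Theorem \ref{t:schl}, there is $N\trianglelefteq\Gamma_0$ such that $K^*$ and $N$ both have finite index in $J^*\coloneqq K^*N$. Being a finite union of cosets of $K^*$ in $\Gamma_0$, the group $J^*$ is contained in $(S^*)^a$ for some integer $a$, and it is the ultraproduct of sets $J_n$. For almost all $n$, $J_n$ is a subgroup and $K_n\leq J_n\subseteq S_n^a$.

The group $J^*$ acts on $\Gamma_0/J^*$ through its finite quotient $J^*/N$. Hence there is $\rho$ such that every element of $J^*$ fixing pointwise the ball of radius $\rho$ about the base point also fixes pointwise the ball of radius $\rho+1$. For almost all $n$, the same is true in $G_n/J_n$, and by transitivity it is true about every vertex. Since this graph is connected, an element that fixes pointwise one ball of radius $\rho$ acts trivially.

Let $N_n\subseteq S_n^a$ be the kernel of the action of $G_n$ on $G_n/J_n$. We have shown that $J_n/N_n$ acts faithfully on a set of at most $(k+1)^\rho$ points. Therefore the cardinality of the image of $S_n$ in $G_n/N_n$ is bounded independently of $n$. Apply Proposition \ref{p:small} to $(G_n/N_n,K_nN_n/N_n)$ and take the preimage in $G_n$. For almost all $n$, we obtain an affine normal subgroup contained in $S_n^{c+a}$, with $c$ independent of $n$. This is a contradiction as soon as $n\geq c+a$.
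\end{proof}

\begin{example}\label{ex:sharp}
The following examples explain the form of the theorem.
\begin{enumerate}
\item Replace each vertex of a cycle of length $N\geq5$ by two vertices, and each edge by a complete bipartite graph $K_{2,2}$. The wreath product $G$ of $\Z/2\Z$ by the dihedral group of the cycle acts on the resulting graph of valency $4$. Any two vertices are exchanged by an element of $G$, so we have a Gelfand pair. Here $|K|=2^N$, and every affine normal subgroup has order at least $2^N/4!$. Thus one can bound the orbits of $F$, but not its order.
\item For $k\geq3$, let $G\coloneqq\Sym(2k-1)$ act on the $(k-1)$-subsets, two of them being adjacent if they are disjoint. This is a primitive Gelfand pair of valency $k$ and diameter $k-1$. As $G$ has no nontrivial abelian normal subgroup, $F$ must be transitive. Thus $c(k)\geq k-1$, and an $F$-orbit may have $\binom{2k-1}{k-1}$ points.
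\item The automorphism group of a regular tree of valency $k\geq3$ and a vertex stabilizer form a permutable pair for which the conclusion fails. Thus finiteness is essential. It was used only in Step 1.
\end{enumerate}
\end{example}

\section{Gelfand pairs of small doubling}\label{s:doubling}

We now drop the bound on the valency. We first note that Petridis's proof \cite{Petridis} of the Pl\"unnecke inequality carries over to our setting.

\begin{lemma}\label{l:plun}
Let $(G,K)$ be a finite permutable pair and let $S$ be admissible with $|S^2|\leq M|S|$. Then $|S^r|\leq M^r|S|$ for all $r\geq1$.
\end{lemma}
\begin{proof}
Let $\mu\leq M$ be the minimum of $|ES|/|E|$ over the nonempty subsets $E$ of $S$. Since
\[
|(E\cup E')S|+|(E\cap E')S|\leq|ES|+|E'S|,
\]
a union of minimizers is a minimizer. Let $E$ be the largest one. Its left and right translates by elements of $K$ are minimizers, so $E=KEK$ and $E$ commutes with $S$. By \cite[Proposition 2.1]{Petridis}, which holds in any group, a minimizer satisfies $|CES|\leq\mu|CE|$ for every $C\subseteq G$. Hence
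\[
|ES^r|=|S^{r-1}ES|\leq\mu|S^{r-1}E|=\mu|ES^{r-1}|,
\]
and $|S^r|\leq|ES^r|\leq\mu^r|E|\leq M^r|S|$.
\end{proof}

\begin{theorem}\label{t:main}
For every $M$ there is $c=c(M)$ with the following property. Let $(G,K)$ be a finite Gelfand pair, or more generally a finite permutable pair, and let $S$ be an admissible set with $|S^2|\leq M|S|$. Then $G$ has an affine normal subgroup $F\subseteq S^c$ such that
\[
(G/F,KF/F)\cong(L\ltimes A,L),
\]
where $|L|\leq c$ and $A$ is an abelian group with at most $c$ generators.
\end{theorem}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $M$, and a subset of $G$ is called \emph{short} if it is contained in $S^r$ with $r$ bounded. We shall construct a short subgroup $K'\geq K$ such that $(G,K')$ has a short admissible set of bounded valency.

\emph{Step 1: a nilpotent section normalized by $K$.}
A maximal family of disjoint translates $gS$ with $g\in S^r$ has at most $M^{r+1}$ members, by Lemma \ref{l:plun}. So $S^r$ is covered by at most $M^{r+1}$ left translates of $S^2$. In particular, $S^2$ is a $2M^5$-approximate group. Let $H_1$, $u_i$, and $G_1$ be given by Theorem \ref{t:bgt} for $T=S^2$. Then every short set is covered by boundedly many left cosets of $G_1$.

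It follows that $K\cap G_1$ has bounded index in $K$, so that the pair $(G_1,H_1)$ has boundedly many $K$-conjugates. Set
\[
G_2\coloneqq\bigcap_{h\in K}hG_1h^{-1}\qquad\text{and}\qquad H_2\coloneqq\bigcap_{h\in K}hH_1h^{-1}.
\]
The group $G_2/H_2$ embeds in a product of boundedly many copies of $G_1/H_1$. Hence it is nilpotent of bounded class, and each of its subgroups has a bounded number of generators. Since $S^r$ is invariant under conjugation by $K$, every short set is covered by boundedly many left cosets of each $hG_1h^{-1}$, and therefore of $G_2$. Consequently,
\begin{equation}\label{e:index}
[B:B\cap G_2]\ \text{ is bounded for every short subgroup }B.
\end{equation}

\emph{Step 2: the subgroup $K'$.}
Choose a short symmetric set $\Omega$ of bounded size that contains $1$, the elements $u_i$, a representative in $S^2$ of each left coset of $G_1$ meeting $S^2$, and coset representatives of $H_1\cap G_2$ in $H_1$. Then
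\begin{equation}\label{e:gen}
G=\langle\Omega,\ H_1\cap G_2\rangle.
\end{equation}
Consider the subgroups $H_1\cap G_2$ and $g^{-1}Kg\cap G_2$, for $g\in\Omega$. Let $\mathcal B$ consist of these subgroups and of their conjugates by a set of coset representatives of $K\cap G_2$ in $K$. This is a bounded family of short subgroups of $G_2$. Let $N$ be the subgroup that they generate. It contains $H_2$ and $K\cap G_2$. As $K\cap G_2$ is normal in $K$, it follows that $K$ normalizes $N$.

We claim that $N$ is short. By Step 1, the nilpotent group $N/H_2$ is generated by the images of boundedly many elements $v_1,\dots,v_m$, each lying in a member of $\mathcal B$. In particular, each cyclic group $\langle v_i\rangle$ is short. In the $j$-th factor of the lower central series of $N/H_2$, every element is a product of $m^j$ elements of the form
\[
[v_{i_1},v_{i_2},\dots,v_{i_j}]^e\equiv[v_{i_1}^e,v_{i_2},\dots,v_{i_j}],\qquad e\in\Z.
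\]
Since the class is bounded, every element of $N$ is a product of an element of $H_2$ and boundedly many powers of the $v_i$. This proves the claim. Thus $K'\coloneqq KN$ is a short subgroup.

\emph{Step 3: reduction to bounded valency.}
By \eqref{e:gen}, the short set $S'\coloneqq K'\Omega K'$ is admissible for $(G,K')$. Let $g\in\Omega$. Since $K'$ commutes with $KgK$, we have $K'gK'=KgK'$, and so
\[
\frac{|K'gK'|}{|K'|}=[g^{-1}Kg:g^{-1}Kg\cap K']\leq[g^{-1}Kg:g^{-1}Kg\cap G_2].
\]
This is bounded by \eqref{e:index}. Hence $S'$ has bounded valency.

By Theorem \ref{t:valency}, applied to $(G,K')$ and $S'$, there is a short normal subgroup $F_1$ of $G$ such that $K'F_1/F_1$ has bounded order. The image of $S'$ in $G/F_1$ then has bounded size, and it is admissible for $(G/F_1,KF_1/F_1)$. Apply Proposition \ref{p:small} to this pair and let $F$ be the preimage in $G$ of the resulting subgroup. Then $F$ is short and affine for $(G,K)$. The bounds on $L$ and $A$ follow from Remark \ref{r:affine}, applied to the image of $S'$.
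\end{proof}

A \emph{coset progression of dimension $m$} in an abelian group is a set of the form $a_0+B+\{n_1a_1+\dots+n_ma_m\colon0\leq n_i<N_i\}$, where $B$ is a finite subgroup. Green and Ruzsa \cite{GR} proved that a finite set $\Sigma$ with $|\Sigma+\Sigma|\leq M|\Sigma|$ lies in a coset progression $Q$ such that the dimension of $Q$ and the ratio $|Q|/|\Sigma|$ are bounded in terms of $M$. We can now extend their theorem from finite abelian groups to all finite Gelfand pairs.

\begin{corollary}[Freiman's theorem for finite Gelfand pairs]\label{c:freiman}
In the setting of Theorem \ref{t:main}, let $p\colon X\to A$ be the projection. There are a constant $C=C(M)$ and a coset progression $Q\subseteq A$ of dimension at most $C$ such that
\[
S/K\subseteq p^{-1}(Q)\qquad\text{and}\qquad|p^{-1}(Q)|\leq C\,|S/K|.
\]
Consequently, $\beta(r)\leq Cr^C\beta(1)$ for all $r\geq1$.
\end{corollary}
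\begin{proof}
Set $\Sigma_0\coloneqq p(S/K)$. Then $p(S^r/K)$ is the $r$-fold sumset $r\Sigma_0$, and $|r\Sigma_0|\cdot|KF|=|S^rF|$. By Lemma \ref{l:plun},
\[
|S|\leq|SF|\leq|S^2F|\leq M^{c+2}|S|.
\]
Hence $|2\Sigma_0|\leq M^{c+2}|\Sigma_0|$ and $|p^{-1}(\Sigma_0)|\leq M^{c+2}|S/K|$. The theorem of Green and Ruzsa now provides $Q$. The last assertion holds because $rQ$ is covered by at most $r^C$ translates of $Q$.
\end{proof}

Taking $r=2$, we see that the conclusion of the corollary implies small doubling in turn. So the description is complete, apart from the values of the constants.

\begin{corollary}\label{c:prim}
In the setting of Theorem \ref{t:main}, suppose that $G$ is faithful and primitive on $X$. Then either $X$ has diameter at most $c$ and $|X|\leq M^c\beta(1)$, or $G=K\ltimes(\Z/\ell\Z)^m$ with $\ell$ prime, $m\leq c$, and $|K|\leq c$.
\end{corollary}
\begin{proof}
The subgroup $F$ is transitive or trivial. In the first case $G=S^c$, and we apply Lemma \ref{l:plun}. In the second case $A$ is a minimal normal subgroup, hence elementary abelian.
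\end{proof}

\section{Spherical representations, eigenvalues, and random walks}\label{s:appl}

In this section, $(G,K)$ is a finite Gelfand pair and $X$ carries a connected invariant graph of valency $k\geq2$, with $n$ vertices and diameter $D$. We denote by $\Delta$ the normalized Laplacian, that is, the identity minus the average over the neighbors, and by $0=\lambda_0<\lambda_1\leq\dots\leq\lambda_{n-1}$ its eigenvalues. Also, $\mu_t\coloneqq e^{-t\Delta}\delta_{x_0}$ is the distribution at time $t$ of the continuous time simple random walk started at $x_0$, and $\pi$ is the uniform distribution on $X$.

\begin{theorem}\label{t:appl}
There is $C=C(k)$ such that, with the above notation, the following holds.
\begin{enumerate}[{\rm (1)}]
\item All subdegrees are at most $C$. In particular, there are at least $n/C$ spherical functions.
\item Every spherical representation is induced from a representation of dimension at most $C$ of a subgroup of $G$.
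\item $D\geq C^{-1}n^{1/\lfloor k/2\rfloor}$ and $\lambda_1\leq Cn^{-2/\lfloor k/2\rfloor}$.
\item $C^{-1}D^{-2}\leq\lambda_1\leq CD^{-2}$ and, for all $t\geq0$,
\[
\tfrac12e^{-\lambda_1t}\leq\|\mu_t-\pi\|_{\rm TV}\leq Ce^{-\lambda_1t}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $F$, $L$, and $A$ be as in Theorem \ref{t:valency} and let $\Sigma$ be as in Remark \ref{r:affine}. Here ``bounded'' means bounded in terms of $k$, and $C_1,C_2,\dots$ depend only on $k$. The $F$-orbits have bounded size.

(1) A $K$-orbit meets at most $|L|\leq k!$ orbits of $F$. The number of spherical functions is the number of $K$-orbits.

(2) By Clifford theory, a spherical representation is induced from an irreducible representation of the inertia group $I$ of some irreducible representation $\psi$ of $F$, and this representation of $I$ is trivial on $\Ker\psi$. Since $\psi$ occurs in the permutation representation on an $F$-orbit, the group $\bar F\coloneqq F/\Ker\psi$ has bounded order $e$. Let $I_0$ be the subgroup of $I/\Ker\psi$ made up of the elements that centralize $\bar F$ and map into $A$. It has bounded index, and it is a central extension of a subgroup of $A$ by the center of $\bar F$. Hence the $e$-th powers are central in $I_0$. As every subgroup of $A$ has at most $k$ generators, the center of $I_0$ has bounded index. Thus $I/\Ker\psi$ has an abelian subgroup of bounded index, and its irreducible representations have bounded dimension.

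(3) The ball of radius $2r$ in $A$ consists of sums $\sum_{a\in\Sigma}n_aa$ with $0\leq n_a\leq2r$. It is covered by boundedly many translates of the set of such sums with $n_a\leq r/k$, which lies in the ball of radius $r$. Balls of $X$ project onto balls of $A$ of the same radius, with fibers of bounded size. Therefore $\beta(2r)\leq C_1\beta(r)$ for all $r\geq1$, and
\begin{equation}\label{e:moderate}
n/\beta(r)\leq C_2(D/r)^{C_2}\qquad\text{for }1\leq r\leq D.
\end{equation}
In particular, the balls of radius $\lfloor D/4\rfloor$ about $x_0$ and about a point at distance $D$ from $x_0$ each contain at least $n/C_3$ points. Using $d(x_0,\cdot)$, minus its mean, as a test function, we get $\lambda_1\leq C_4D^{-2}$.

The involutions in $\Sigma$ generate a subgroup of order at most $2^k$, and the other elements of $\Sigma$ form at most $\lfloor k/2\rfloor$ pairs $\{a,-a\}$. Hence $|A|\leq2^k(2D+1)^{\lfloor k/2\rfloor}$. Both inequalities in (3) follow.

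(4) We follow the moderate growth method of Diaconis and Saloff-Coste \cite{DSC}. Let $E_r$ denote the operator that averages over balls of radius $r$. For every pair $(x,y)$ with $d(x,y)\leq r$, choose a geodesic from $x$ to $y$ uniformly at random. Each $G$-orbit of directed edges has at least $n$ elements, so the expected number of chosen geodesics through a given directed edge is at most $r\beta(r)$. The Cauchy--Schwarz inequality then gives
\[
\|f-E_rf\|^2\leq\frac1{\beta(r)}\sum_{d(x,y)\leq r}|f(x)-f(y)|^2\leq2kr^2\langle\Delta f,f\rangle.
\]
For $r=D$ this yields $\lambda_1\geq1/(2kD^2)$; the upper bound for $\lambda_1$ was obtained in (3).

In general, a unit eigenfunction $f$ with eigenvalue at most $1/(8kr^2)$ satisfies $\|E_rf\|\geq1/2$. The squared Hilbert--Schmidt norm of $E_r$ is $n/\beta(r)$, so there are at most $4n/\beta(r)$ such eigenvalues. Given $\lambda\geq\lambda_1$, we apply this and \eqref{e:moderate} with $r=\lfloor(8k\lambda)^{-1/2}\rfloor$; if this integer is zero, we simply bound $n$ by \eqref{e:moderate} with $r=1$. Since $\lambda D^2\leq C_4\lambda/\lambda_1$, we find that the number of eigenvalues not exceeding $\lambda$ is at most $C_5(\lambda/\lambda_1)^{C_5}$. Hence $\sum_{j\geq1}e^{-2\lambda_j/\lambda_1}$ is bounded. By transitivity, for $t\geq1/\lambda_1$ we have
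\[
4\|\mu_t-\pi\|_{\rm TV}^2\leq\sum_{j\geq1}e^{-2\lambda_jt}\leq e^{2-2\lambda_1t}\sum_{j\geq1}e^{-2\lambda_j/\lambda_1}.
\]
This proves the upper bound, which is trivial for $t\leq1/\lambda_1$. For the lower bound, integrate against a $\lambda_1$-eigenfunction whose modulus is largest at $x_0$.
\end{proof}

\begin{remark}
Part (1) extends the bound on subdegrees given by the Sims conjecture from primitive groups to all multiplicity-free groups. It fails for general transitive groups, as the graphs of valency $4$ of Praeger and Xu \cite{PX} show. Part (3) says, in particular, that Gelfand pairs never yield a family of expanders of bounded valency. For Cayley graphs of abelian groups, a bound of this form on $\lambda_1$ is due to Friedman, Murty, and Tillich \cite{FMT}. Both exponents in (3) are optimal: take $K=\{1\}$ and $G=(\Z/N\Z)^{\lfloor k/2\rfloor}$, multiplied by $\Z/2\Z$ if $k$ is odd. Part (4) shows that a sequence of these random walks can exhibit cutoff only if the valency tends to infinity, as it does in the Ehrenfest and Bernoulli--Laplace models.
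\end{remark}

\section{Open problems}

We end with three questions that our methods do not answer. The first asks whether Example \ref{ex:sharp}.(2) is essentially the worst case.

\begin{openproblem}
Determine whether in Theorem \ref{t:valency} the $F$-orbits can be taken of size at most $C^k$, with $C$ an absolute constant. This would imply that expanders arising from Gelfand pairs have valency at least of order $\log|X|$.
\end{openproblem}

We used the group in an essential way, above all through Theorem \ref{t:sims}. In view of \cite{BDKM}, the following seems natural.

\begin{openproblem}
Let a finite commutative association scheme have a connected symmetric relation of valency $k$. Determine whether it has a quotient which is a translation scheme, with fibers of size bounded in terms of $k$.
\end{openproblem}

Finally, Lemma \ref{l:par} is no longer available when multiplicities are allowed.

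\begin{openproblem}
Let $G$ act transitively on a finite connected graph of valency $k$, and suppose that all multiplicities in the permutation representation are at most $m$. Determine whether $G$ has a normal subgroup $F$ such that the $F$-orbits have bounded size and $G/F$ has an abelian subgroup of bounded index, with bounds depending only on $k$ and $m$.
\end{openproblem}

\end{document}
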